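\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\setlist[enumerate]{label=\textnormal{(\arabic*)}}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\FP}{\mathrm{FP}}
\newcommand{\bt}[1]{b^{(2)}_{#1}}
\newcommand{\D}{\mathcal D}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathrm H}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Tor}{Tor}

\title{On the coherence of free-by-polycyclic groups and RFRS groups}
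\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that free-by-polycyclic groups are coherent and have coherent group algebras over every field. We use this to extend the characterisation of virtually free-by-cyclic RFRS groups to all dimensions: a finitely generated RFRS group is virtually free-by-abelian if and only if it has finite cohomological dimension and a coherent group algebra, if and only if it is of type $\FP$ and the $\ell^2$-Betti numbers of all its subgroups vanish above degree one. It follows that a finitely generated virtually special group is coherent if and only if it is virtually free-by-abelian, which confirms a conjecture of Fisher for these groups. We also classify the coherent cubulated hyperbolic groups; all of them have virtual cohomological dimension at most three.
\end{abstract}

\maketitle

\section{Introduction}

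A group is \emph{coherent} if its finitely generated subgroups are finitely presented, and a ring is \emph{coherent} if its finitely generated left ideals are finitely presented. For two-dimensional residually finite rationally solvable (RFRS) groups, both properties are governed by $\ell^2$-homology. Extending work of Kielak and Linton \cite{KL}, Fisher proved that a finitely generated RFRS group $G$ with $\cd_\Q(G)\leqslant 2$ is virtually free-by-cyclic exactly when $\bt{2}(G)=0$ \cite[Theorem A]{Fis24}. Such a group is coherent by the theorem of Feighn and Handel \cite{FH}. Fisher, Linton, and S\'anchez-Peralta then showed that, conversely, coherence forces $\bt{2}(G)=0$ \cite{FLS}. In arbitrary dimension there is the following prediction.

\begin{conj}[{Fisher \cite[Conjecture 1.4]{Fis25}}]\label{conj}
For a RFRS group $G$ of type $\FP$, the following are equivalent:
\begin{enumerate}[label=\textnormal{(\alph*)}]
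\item $G$ is coherent;
\item $\Q[G]$ is coherent;
\item $\bt{i}(K)=0$ for all subgroups $K\leqslant G$ and all $i\geqslant 2$.
\end{enumerate}
\end{conj}

In \cite{Fis25}, condition (c) is phrased in terms of the weak dimension of the algebra of affiliated operators. It is shown there to be equivalent to the condition above, and also to $G$ being obtained from a free group by a finite sequence of cyclic or finite extensions. The implication (b) $\Rightarrow$ (c) and the two-dimensional case are proved in \cite{FLS}. Our main result supplies (c) $\Rightarrow$ (a) and (c) $\Rightarrow$ (b) in every dimension, and identifies the groups in question.

We call a group \emph{free-by-abelian} (respectively, \emph{free-by-polycyclic}) if it has a free normal subgroup, of any rank, with abelian (respectively, polycyclic) quotient. The numbers $\bt{i}(G;k)$ are the $\ell^2$-Betti numbers over a field $k$; for $k=\Q$ they are the usual ones.

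\begin{mainthm}\label{thm:A}
Let $G$ be a nontrivial finitely generated RFRS group and let $k$ be a field. The following are equivalent:
\begin{enumerate}
\item $G$ is virtually free-by-abelian;
\item $k[G]$ is coherent and $\cd_k(G)<\infty$;
\item every finitely generated subgroup of $G$ is of type $\FP(k)$;
\item $G$ is of type $\FP(k)$, and $\bt{i}(K;k)=0$ for all $K\leqslant G$ and all $i\geqslant 2$.
\end{enumerate}
If these conditions hold, then $G$ is coherent and is virtually free-by-$\Z^{n-1}$, where $n=\cd_k(G)$.
\end{mainthm}

When $n\leqslant 2$, condition (4) amounts to $\bt{2}(G;k)=0$ by \cite[Proposition 3.7 and Theorem 3.10]{JZL}, so \cite[Theorem A]{Fis24} is the case $n\leqslant 2$ of Theorem~\ref{thm:A}. The finiteness assumption in (4) cannot be removed, as the RFRS group $\Z\wr\Z$ shows. The implication (2) $\Rightarrow$ (3) is standard, and (3) $\Rightarrow$ (4) is due to Fisher, Linton, and S\'anchez-Peralta \cite[Theorem 1.3]{FLS}; we obtain it here by a different argument. The implication (4) $\Rightarrow$ (1) sharpens the theorem of \cite{Fis25} quoted above, in which the free subgroup is only subnormal. The cycle is closed by the next result, which needs no residual hypothesis.

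\begin{mainthm}\label{thm:B}
Let $G$ be a virtually free-by-polycyclic group. Then $G$ is coherent, and $k[G]$ is coherent for every field $k$. Moreover, every finitely generated subgroup of $G$ has a finite-index subgroup with a finite classifying space.
\end{mainthm}

For free-by-cyclic groups, coherence of the group is the Feighn--Handel theorem and coherence of the group algebra follows from work of Henneke and L\'opez-\'Alvarez \cite{HL}. Building on the methods of Jaikin-Zapirain and Linton \cite{JZL}, Fisher and Klinge treated free-by-polycyclic groups of rational cohomological dimension two \cite{FK}; see also \cite{FS}. As far as we know, Theorem~\ref{thm:B} is new already for free-by-$\Z^2$ groups.

The principal examples of RFRS groups are the special groups of Haglund and Wise \cite{HW08}. For them we obtain a complete answer.

\begin{maincor}\label{cor:C}
Let $G$ be a finitely generated virtually special group and let $k$ be a field. The following are equivalent:
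\begin{enumerate}
\item $G$ is coherent;
\item $k[G]$ is coherent;
\item $G$ is virtually free-by-abelian.
\end{enumerate}
If $G$ is of type $\FP(\Q)$, then they are also equivalent to:
\begin{enumerate}[resume]
\item $\bt{2}(K)=0$ for every subgroup $K\leqslant G$.
\end{enumerate}
In particular, Conjecture~\ref{conj} holds for virtually special groups.
\end{maincor}

All four conditions are thus equivalent for virtually compact special groups and for finitely generated Coxeter groups \cite{HW10}. It was shown in \cite[Corollary 1.4]{FLS} that a finitely generated coherent virtually special group is an iterated cyclic or finite extension of a free group, and the converse was conjectured there. Corollary~\ref{cor:C} strengthens the conclusion to a condition that is both necessary and sufficient. It also gives that converse for groups of type $\FP(\Q)$, since such iterated extensions satisfy (4).

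Wise has suggested that coherence is a low-dimensional phenomenon \cite[Section 3]{Wise}. Our last result confirms this for cubulated hyperbolic groups, which are virtually special by Agol's theorem \cite{Agol13}.

\begin{maincor}\label{cor:D}
A hyperbolic virtually special group is coherent if and only if it is virtually $N$-by-cyclic, where $N$ is a free product of a free group and finitely many closed surface groups. In particular, every cubulated hyperbolic group of virtual cohomological dimension at least $4$ is incoherent.
\end{maincor}

In the appendix to \cite{FLS}, Linton obtained this structure under the stronger assumption that every finitely generated subgroup is hyperbolic.

One implication of Conjecture~\ref{conj} is not proved here: we do not know whether (a) $\Rightarrow$ (c) for RFRS groups that are not virtually special. By Theorem~\ref{thm:A}, this is equivalent to asking whether the finitely generated subgroups of a coherent RFRS group of type $\FP$ must be of type $\FP_\infty(\Q)$.

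\subsection{Summary of the proof}

The known proofs of coherence through $\ell^2$-homology rest on an observation of Jaikin-Zapirain and Linton \cite[Lemma 3.1]{JZL}: a projective module is finitely generated once its rank over a division ring is finite. In dimension two the relevant relation modules are projective, but in higher dimensions they need not be. We replace this observation by the following analogue of the Hilbert basis theorem, to which it reduces when $F$ is trivial.

\begin{mainthm}\label{thm:E}
Let $F$ be a free normal subgroup of a group $G$ such that $G/F$ is poly-$\Z$, and let $\D$ be the universal field of fractions of $k[F]$. If $M$ is a finitely generated $k[G]$-module with $\Tor_1^{k[F]}(\D,M)=0$, then $M$ is finitely presented.
\end{mainthm}

Every left ideal of $k[G]$ satisfies the condition on $\Tor_1$, and Theorem~\ref{thm:B} follows quickly. Theorem~\ref{thm:E} is proved by induction on the Hirsch length of $G/F$. As in Hilbert's argument, we filter $M$ by degree and show that the successive quotients stabilise. The quotients of the obvious filtration need not satisfy the condition on $\Tor_1$, and the main point is that one can enlarge two of its terms, keeping them finitely generated, so that all later quotients do.

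For the other implications of Theorem~\ref{thm:A}, we divide a module by a free submodule of full rank and apply Kielak's fibring method \cite{Kielak} to the $\ell^2$-torsion quotient. This is a version for modules of the device by which Kielak and Linton remove the first $\ell^2$-Betti number \cite{KL}. Iterating it produces the abelian quotient. It also shows that every nontrivial finitely generated RFRS group has a virtual map onto $\Z$ whose kernel is the free product of a finitely generated group and a free group (Proposition~\ref{prop:split}), and this leads to Corollary~\ref{cor:D}.

\section{Preliminaries}

Throughout, $k$ is a field and modules are left modules. We write $I_G$ for the augmentation ideal of $k[G]$. If $K\leqslant G$, we identify $k[G]\otimes_{k[K]}I_K$ with the left ideal $k[G]I_K$. This ideal contains $g-1$ if and only if $g\in K$, so it is finitely generated if and only if $K$ is.

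\subsection{Division rings}\label{sec:div}

Let $F$ be a free group. The ring $k[F]$ is a free ideal ring, so submodules of free $k[F]$-modules are free \cite{Lewin}. It therefore embeds in a \emph{universal field of fractions} $\D$, which is a division ring with the following properties \cite[Chapter 7]{Cohn}. Every automorphism of $k[F]$ extends uniquely to $\D$. Every $m\times n$ matrix over $k[F]$ that has rank $r$ over $\D$ is the product of an $m\times r$ matrix and an $r\times n$ matrix over $k[F]$.

Now let $G$ be a RFRS group (see \cite{Agol08} for the definition). Then $G$ is locally indicable, its subgroups are RFRS, and $k[G]$ has a Hughes-free division ring of fractions $\D_G$ \cite[Corollary 1.3]{JZ}. For $K\leqslant G$, the division closure of $k[K]$ in $\D_G$ is $\D_K$, and the multiplication map
\begin{equation}\label{eq:linnell}
\D_K\otimes_{k[K]}k[G]\longrightarrow \D_G
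\end{equation}
is injective \cite[Corollary 8.3]{Grater}. It is bijective if $K$ has finite index. If $K$ is normal and $G/K\cong\Z$, then its source is a skew Laurent polynomial ring over $\D_K$, of which $\D_G$ is the Ore localisation. By definition,
\[
\bt{i}(G;k)=\dim_{\D_G}\Tor_i^{k[G]}(\D_G,k).
\]

\begin{lem}\label{lem:betti}
Let $G$ be a RFRS group, let $K\leqslant G$, and let $i\geqslant 0$.
\begin{enumerate}
\item For every $k[K]$-module $M$,
\[
\Tor_i^{k[G]}(\D_G,k[G]\otimes_{k[K]}M)\cong \D_G\otimes_{\D_K}\Tor_i^{k[K]}(\D_K,M).
\]
\item If $K$ has finite index, then $\bt{i}(G;k)=0$ if and only if $\bt{i}(K;k)=0$.
\item If $K$ is normal, $G/K\cong\Z$, and $\bt{i}(K;k)<\infty$, then $\bt{i}(G;k)=0$.
\item If $\bt{i}(-;k)$ vanishes for all finitely generated subgroups of $G$, then it vanishes for all subgroups.
\end{enumerate}
\end{lem}

\begin{proof}
These facts are standard. Items (1) and (2) follow from Shapiro's lemma. In (3), the module $\Tor_i^{k[G]}(\D_G,k)$ is the Ore localisation of $\Tor_i^{k[K]}(\D_K,k)$, which is finite-dimensional over $\D_K$ and hence torsion. Item (4) follows from (1), as group homology commutes with directed unions.
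\end{proof}

\subsection{Novikov rings}

Let $\chi\colon H\to\R$ be a nonzero homomorphism. The \emph{Novikov ring} $\widehat{k[H]}^{\chi}$ consists of the formal $k$-linear combinations of elements of $H$ whose support meets each set $\{\chi\leqslant c\}$ in a finite set. The RFRS condition enters our arguments through the following form of Kielak's theorem \cite{Kielak}, which was extended to positive characteristic in \cite{JZ}.

\begin{prop}\label{prop:kielak}
Let $G$ be a nontrivial finitely generated RFRS group and let $P_\bullet$ be a bounded complex of finitely generated projective $k[G]$-modules such that $\Hom_{k[G]}(P_\bullet,\D_G)$ is acyclic. Then there are a finite-index subgroup $H\leqslant G$ and an epimorphism $\chi\colon H\to\Z$ such that both complexes $\Hom_{k[H]}(P_\bullet,\widehat{k[H]}^{\pm\chi})$ are acyclic.
\end{prop}

\begin{proof}
The statement for cohomology in a single degree is \cite[Proposition 3.2]{Fis24}, which provides a nonempty antipodally symmetric open set of suitable classes in $\HH^1(H;\R)$. Apply it in degree $0$ to the direct sum of those shifts of $P_\bullet$ that are nonzero in degree $0$, choose a nonzero rational class in the open set, and rescale.
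\end{proof}

\subsection{Finiteness properties}\label{sec:fin}

A module is of \emph{type $\FP_\infty$} if it has a resolution by finitely generated projective modules, and of \emph{type $\FP$} if it also has finite projective dimension. A group $G$ is of type $\FP_\infty(k)$ or $\FP(k)$ if the trivial $k[G]$-module $k$ is of the corresponding type. By Brown's criterion \cite{Brown}, a module $M$ is of type $\FP_\infty$ if and only if every functor $\Ext^i(M,-)$ commutes with direct limits.

Over a coherent ring, finitely presented modules are of type $\FP_\infty$. As $k[G]$ is free over the group algebra of any subgroup, coherence of $k[G]$ passes to subgroups. In particular, if $k[G]$ is coherent, then all finitely generated subgroups of $G$ are of type $\FP_\infty(k)$. Coherence of $G$ and coherence of $k[G]$ are both commensurability invariants. Among torsion-free groups so is $\cd_k$, by Serre's theorem, and a torsion-free group with $\cd_k\leqslant 1$ is free \cite{Dunwoody}.

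\subsection{Free factors}

We need a well-known consequence of the Almost Stability Theorem of Dicks and Dunwoody.

\begin{lem}\label{lem:DD}
Let $N$ be a torsion-free group and let $\delta\colon N\to E$ be a derivation into a free $k[N]$-module. Then $\{g\in N:\delta(g)=0\}$ is a free factor of $N$.
\end{lem}

\begin{proof}
View $E$ as the finitely supported functions in $k^X$, where $X$ is a free $N$-set. The module $k^X$ is coinduced, so there is $v\in k^X$ with $\delta(g)=gv-v$ for all $g$. Hence the set of functions that differ from $v$ at only finitely many points is $N$-invariant. By \cite[Theorem III.8.5]{DD}, any such invariant class is the vertex set of an $N$-tree with finite edge stabilisers. Here the edge stabilisers are trivial, so the stabiliser of $v$ is a free factor.
\end{proof}

\section{Free-by-polycyclic groups}

In this section $F$ is a free normal subgroup of $G$, the quotient $G/F$ is poly-$\Z$, and $\D$ is the universal field of fractions of $k[F]$. For a $k[F]$-module $M$ we write $M_\D=\D\otimes_{k[F]}M$.

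The conjugation action of $G$ on $k[F]$ extends to $\D$. For $F\leqslant H\leqslant G$, this makes $k[H]_\D$ into a crossed product $\D*(H/F)$. It is an iterated skew Laurent polynomial ring over $\D$, and so it is Noetherian. If $M$ is a $k[H]$-module, then $M_\D$ is a $\D*(H/F)$-module via $h(d\otimes m)=hdh^{-1}\otimes hm$, and it is finitely generated if $M$ is.

\begin{defn}
A $k[F]$-module $M$ is \emph{admissible} if $\Tor_1^{k[F]}(\D,M)=0$. A submodule $B\leqslant M$ is \emph{independent} if $B_\D\to M_\D$ is injective. We apply these terms to $k[H]$-modules by restriction to $k[F]$.
\end{defn}

Independence is modelled on the $L^2$-independence of subgroups \cite{AJZ}; related conditions on modules are studied for free-by-cyclic groups in \cite{JKS}. Direct limits of admissible modules are admissible. So are submodules of admissible modules, because $\Tor_2$ vanishes over $k[F]$. If $M$ is admissible, then $B\leqslant M$ is independent if and only if $M/B$ is admissible.

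\begin{lem}\label{lem:carry}
Let $L$ be a $k[F]$-module and let $\eta\in\Tor_1^{k[F]}(\D,L)$. There is a finitely generated submodule $Y\leqslant L$ with $Y_\D=0$ such that $\eta$ lies in the image of $\Tor_1^{k[F]}(\D,Y)$.
\end{lem}

\begin{proof}
Write $L=E/R$ with $E$ free. Then $\eta$ is an element $\sum_{i=1}^m d_i\otimes z_i$ of the kernel of $R_\D\to E_\D$. Let $r$ be the dimension of the span of $z_1,\dots,z_m$ in $E_\D$. Factorising the matrix whose rows are the $z_i$, as in Section~\ref{sec:div}, gives $y_1,\dots,y_r\in E$ such that every $z_i$ lies in $E'=\sum_j k[F]y_j$. Comparing dimensions, we see that the $y_j$ are linearly independent in $E_\D$ and have the same span as the $z_i$. Thus $E'$ is free, $E'_\D\to E_\D$ is injective, and $(E'\cap R)_\D\to E'_\D$ is surjective.

Put $Y=E'/(E'\cap R)\leqslant L$. The surjectivity says that $Y_\D=0$. The injectivity shows that $\sum d_i\otimes z_i$, regarded as an element of $(E'\cap R)_\D$, vanishes in $E'_\D$. It therefore defines a class in $\Tor_1^{k[F]}(\D,Y)$ that maps to $\eta$.
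\end{proof}

\begin{lem}\label{lem:hull}
Let $F\leqslant H\leqslant G$, let $M$ be a $k[H]$-module, and let $B\leqslant M$ be a finitely generated $k[H]$-submodule. There is a finitely generated independent $k[H]$-submodule $B'\leqslant M$ containing $B$ such that $B_\D$ and $B'_\D$ have the same image in $M_\D$.
\end{lem}

\begin{proof}
As $\D*(H/F)$ is Noetherian, the kernel $J$ of $B_\D\to M_\D$ is finitely generated over it. Lift a finite generating set of $J$ to classes $\eta_1,\dots,\eta_s\in\Tor_1^{k[F]}(\D,M/B)$, and let $Y_1,\dots,Y_s\leqslant M/B$ be given by Lemma~\ref{lem:carry}. Let $Y$ be the $k[H]$-submodule that they generate, and let $B'$ be its preimage in $M$. Both $Y$ and $B'$ are finitely generated over $k[H]$.

The module $Y$ is the sum of the translates $hY_j$, and $(hY_j)_\D=0$, so $Y_\D=0$. Hence $B_\D\to B'_\D$ is surjective. Its kernel is a $\D*(H/F)$-submodule of $J$, and it contains the chosen generators because each $\eta_j$ comes from $\Tor_1^{k[F]}(\D,Y)$. Therefore $B'_\D\cong B_\D/J$, which embeds in $M_\D$.
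\end{proof}

We call $B'$ a \emph{hull} of $B$.

\begin{proof}[Proof of Theorem~\ref{thm:E}]
We induct on the Hirsch length of $G/F$. If $G=F$, write $M=k[F]^m/R$. Then $R$ is free and $R_\D$ embeds in $\D^m$, so $R$ has rank at most $m$.

Otherwise $G=H\rtimes\langle t\rangle$, where $F\leqslant H$ and $H/F$ is poly-$\Z$ of smaller Hirsch length. We will twice use the following construction. Let $V_e\leqslant V_{e+1}\leqslant\cdots$ be $k[H]$-submodules of a $k[G]$-module such that $tV_e\leqslant V_{e+1}$ and $V_{d+1}=V_d+tV_d$ for all $d>e$. For $d>e$, set
\[
\overline V_d=t^{-d}V_d/t^{-d}V_{d-1}.
\]
Inclusion induces $k[H]$-linear surjections $\overline V_d\to\overline V_{d+1}$, and such a surjection is injective if and only if
\begin{equation}\label{eq:stable}
x\in V_d\ \text{ and }\ tx\in V_d\quad\Longrightarrow\quad x\in V_{d-1}.
\end{equation}

\emph{Step 1: a filtration over $\D$.} Choose a finitely generated $k[H]$-submodule $W\leqslant M$ that generates $M$ over $k[G]$. Let $X_d$ be the image of $(W+tW+\dots+t^dW)_\D$ in $M_\D$, so that $X_{d+1}=X_d+tX_d$. The modules $\overline X_d$ are finitely generated over the Noetherian ring $\D*(H/F)$, so the surjections between them are eventually injective. Fix $e$ such that $(X_d)$ satisfies \eqref{eq:stable} for all $d>e$.

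\emph{Step 2: an independent filtration of $M$.} Let $M_e$ be a hull of $W+\dots+t^eW$ over $k[H]$, let $M_{e+1}$ be a hull of $M_e+tM_e$, and put $M_{d+1}=M_d+tM_d$ for $d>e$. Each $M_d$ is finitely generated over $k[H]$, and the image of $(M_d)_\D$ in $M_\D$ is $X_d$.

We claim that every $M_d$ is independent. Suppose that $d>e$ and that $M_{d-1}$ and $M_d$ are independent, and identify $(M_{d-1})_\D$ and $(M_d)_\D$ with $X_{d-1}$ and $X_d$. Every $\xi\in(M_{d+1})_\D$ has the form $y+tz$ with $y,z\in (M_d)_\D$. If $\xi$ vanishes in $M_\D$, then $tz=-y\in X_d$ there, so $z\in (M_{d-1})_\D$ by \eqref{eq:stable}. Since $tM_{d-1}\leqslant M_d$, it follows that $\xi$ comes from $(M_d)_\D$. This module embeds in $M_\D$, so $\xi=0$. The claim follows by induction on $d$.

\emph{Step 3: the filtration stabilises.} Translates of independent submodules are independent. Hence, for $d>e$, the module $M/t^{-d}M_{d-1}$ is admissible, and so is its submodule $\overline M_d$. The direct limit $\overline M_\infty$ of the modules $\overline M_d$ is therefore admissible. It is a quotient of $\overline M_{e+1}$, so it is finitely generated over $k[H]$, and by the inductive hypothesis it is finitely presented. Thus the kernel of $\overline M_{e+1}\to\overline M_\infty$ is finitely generated, and there is $c>e$ such that $(M_d)$ satisfies \eqref{eq:stable} for all $d\geqslant c$.

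\emph{Step 4: a presentation.} Consider the complex of $k[G]$-modules
\[
k[G]\otimes_{k[H]}M_{c-1}\xrightarrow{\ \partial\ } k[G]\otimes_{k[H]}M_c\longrightarrow M\longrightarrow 0,
\]
where $\partial(g\otimes x)=g\otimes x-gt^{-1}\otimes tx$ and the second map is multiplication. The second map is surjective because $W\leqslant M_c$. After multiplication by a power of $t$, an element of its kernel has the form $\sum_{i=0}^m t^i\otimes x_i$ with $x_i\in M_c$. If $m=0$, this element is zero. If $m>0$, then
\[
t^mx_m=-\sum_{i<m}t^ix_i\in M_{c+m-1},
\]
and $m$ applications of \eqref{eq:stable} give $x_m\in M_{c-1}$. Subtracting $\partial(t^m\otimes x_m)$ then lowers $m$. This shows that the complex is exact.

Finally, $M_{c-1}$ is finitely generated over $k[H]$, while $M_c$ is finitely generated and admissible, and so is finitely presented by the inductive hypothesis. Hence $M$ is finitely presented over $k[G]$.
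\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Polycyclic groups are virtually poly-$\Z$, so we may assume that $G$ has a free normal subgroup $F$ with $G/F$ poly-$\Z$. Left ideals of $k[G]$ are free over $k[F]$, and hence admissible. By Theorem~\ref{thm:E}, $k[G]$ is coherent.

It remains to show that every finitely generated $K\leqslant G$ has a finite classifying space. We induct on the Hirsch length of the poly-$\Z$ group $K/(K\cap F)$. If this is zero, then $K$ is free of finite rank. Otherwise, choose an epimorphism $\chi\colon K\to\Z$ that vanishes on $K\cap F$. As $\Q[G]$ is coherent, $K$ is of type $\FP_2(\Q)$. By a theorem of Bieri and Strebel \cite[Theorem A]{BS}, a group of type $\FP_2$ over a nonzero commutative ring with an epimorphism $\chi$ to $\Z$ is an HNN extension whose base and associated subgroups are finitely generated and lie in $\ker\chi$. These subgroups have finite classifying spaces by induction, and therefore so does $K$.
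\end{proof}

\section{Proof of the main result}

The first lemma is a version of Ranicki's criterion \cite{Ranicki}. We follow the proof in \cite{Fis25}, which uses the exact sequence from \cite[Theorem 3.5]{Fis24}, credited there to Jaikin-Zapirain.

\begin{lem}\label{lem:fibre}
Let $G$ be a nontrivial finitely generated RFRS group and let $d\geqslant1$. Let $T$ be a $k[G]$-module of type $\FP$ and of projective dimension at most $d$ such that $\Tor_i^{k[G]}(\D_G,T)=0$ for all $i\geqslant 0$. Then there are a finite-index subgroup $H\leqslant G$ and an epimorphism $\chi\colon H\to\Z$ such that, over $k[\ker\chi]$, the module $T$ is of type $\FP$ and of projective dimension at most $d-1$.
\end{lem}

\begin{proof}
Let $P_\bullet$ be a finite projective resolution of $T$. The complex $\D_G\otimes_{k[G]}P_\bullet$ is acyclic, and hence so is its dual $\Hom_{k[G]}(P_\bullet,\D_G)$. Take $H$ and $\chi$ from Proposition~\ref{prop:kielak}, and put $N=\ker\chi$. The complexes $\Hom_{k[H]}(P_\bullet,\widehat{k[H]}^{\pm\chi})$ are bounded acyclic complexes of projective modules, so they are contractible. Tensoring them with a module $U$ over the respective Novikov ring, we find that $\Ext^i_{k[H]}(T,U)=0$ for all $i$.

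Choose $t\in H$ with $\chi(t)=1$, and let $V$ be a $k[N]$-module. The module coinduced from $V$ is $\prod_{j\in\Z}t^j\otimes V$. Its submodules $V^+$ and $V^-$, consisting of the elements whose support is bounded below and above respectively, are modules over the two Novikov rings. There is an exact sequence
\[
0\to k[H]\otimes_{k[N]}V\to V^+\oplus V^-\to \prod_{j\in\Z}t^j\otimes V\to 0.
\]
Together with Shapiro's lemma, it gives isomorphisms
\[
\Ext^i_{k[N]}(T,V)\cong\Ext^{i+1}_{k[H]}(T,k[H]\otimes_{k[N]}V)
\]
that are natural in $V$. The right-hand side vanishes for $i\geqslant d$ and commutes with direct limits in $V$. The lemma now follows from Brown's criterion.
\end{proof}

\begin{lem}\label{lem:free}
Let $G$ be a RFRS group and let $M$ be a finitely generated $k[G]$-module. There is a finitely generated free submodule $E\leqslant M$ such that $\D_G\otimes_{k[G]}(M/E)=0$ and such that
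\[
\D_K\otimes_{k[K]}E\to\D_K\otimes_{k[K]}M
\]
is injective for every $K\leqslant G$.
\end{lem}

\begin{proof}
Let $E$ be generated by elements $m_1,\dots,m_r\in M$ that map to a basis of $\D_G\otimes_{k[G]}M$. Then $E\cong k[G]^r$ and $\D_G\otimes_{k[G]}(M/E)=0$. The composite of the displayed map with $\D_K\otimes_{k[K]}M\to\D_G\otimes_{k[G]}M\cong\D_G^r$ is a direct sum of $r$ copies of \eqref{eq:linnell}, so it is injective.
\end{proof}

We can now construct the abelian quotient. Its free kernel will be normal because at each stage we induce the module back up to a finite-index subgroup of $G$.

\begin{prop}\label{prop:drop}
Let $G$ be a finitely generated RFRS group and let $M$ be a $k[G]$-module of type $\FP$ and of projective dimension at most $d$. Suppose that
\begin{equation}\label{eq:tor}
\Tor_i^{k[K]}(\D_K,M)=0\quad\text{for all }K\leqslant G\text{ and all }i\geqslant1.
\end{equation}
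Then there are a finite-index subgroup $H\leqslant G$ and a homomorphism $\varphi\colon H\to\Z^d$ such that $M$ is projective over $k[\ker\varphi]$.
\end{prop}

\begin{proof}
We induct on $d$, and may assume that $d\geqslant1$ and that $G$ is nontrivial. Take $E$ from Lemma~\ref{lem:free} and put $T=M/E$. Then $T$ is of type $\FP$ and has projective dimension at most $d$. By the long exact sequence for $\Tor$ and the injectivity in Lemma~\ref{lem:free}, it satisfies \eqref{eq:tor}. Since also $\D_G\otimes_{k[G]}T=0$, Lemma~\ref{lem:fibre} provides a finite-index subgroup $H_1$ and an epimorphism $\chi\colon H_1\to\Z$, with kernel $N$, such that $T$ is of type $\FP$ and of projective dimension at most $d-1$ over $k[N]$.

The $k[H_1]$-module $M'=k[H_1]\otimes_{k[N]}T$ is then of type $\FP$ and of projective dimension at most $d-1$. As $N$ is normal in $H_1$ and $T$ is a $k[H_1]$-module, Mackey's formula shows that the restriction of $M'$ to any $K\leqslant H_1$ is a direct sum of copies of $k[K]\otimes_{k[K\cap N]}T$. So $M'$ satisfies \eqref{eq:tor} for subgroups of $H_1$, by Lemma~\ref{lem:betti}(1).

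By induction, there are a finite-index subgroup $H\leqslant H_1$ and a homomorphism $\psi\colon H\to\Z^{d-1}$ such that $M'$ is projective over $k[\ker\psi]$. Put $\varphi=(\chi|_H,\psi)$, so that $\ker\varphi=N\cap\ker\psi$. Over $k[N]$, the module $T$ is a direct summand of $M'$. Hence $T$ is projective over $k[\ker\varphi]$, and so is $M$, because $E$ is free.
\end{proof}

The next proposition makes no assumption on $\ell^2$-Betti numbers. Theorem~\ref{thm:A} uses only the case $A=G$; the general case is needed for Corollary~\ref{cor:D}.

\begin{prop}\label{prop:split}
Let $G$ be a finitely generated RFRS group and let $A\leqslant G$ be a nontrivial finitely generated subgroup. There are a finite-index subgroup $H\leqslant G$ and an epimorphism $\chi\colon H\to\Z$, nonzero on $A\cap H$, such that
\[
A\cap\ker\chi=B*F,
\]
where $B$ is finitely generated and $F$ is free.
\end{prop}

\begin{proof}
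Let $M=k[G]I_A$ and take $E\leqslant M$ from Lemma~\ref{lem:free}. Write $M/E=k[G]^m/R$. The submodule $R$ spans $\D_G^m$, so it contains a basis of $\D_G^m$. Hence $M/E$ is a quotient of the cokernel $T$ of a square matrix over $k[G]$ that is invertible over $\D_G$. Fix $1\neq a\in A$. The module
\[
T\oplus k[G]/k[G](a-1)=T\oplus k[G/\langle a\rangle]
\]
is also the cokernel of such a matrix, so Lemma~\ref{lem:fibre} applies to it with $d=1$. We obtain $H$ and $\chi$ such that $M/E$ and $k[G/\langle a\rangle]$ are finitely generated over $k[K]$, where $K=\ker\chi$. In particular $K\backslash G/\langle a\rangle$ is finite, so $\chi$ is nonzero on $\langle a\rangle\cap H$.

We first decompose $M$ over $k[K]$. Choose a finitely generated $k[K]$-submodule $M_0$ with $M=M_0+E$, and fix a $k[K]$-basis of $E$. Inside $\D_K\otimes_{k[K]}M$, the image of $\D_K\otimes_{k[K]}M_0$ meets the subspace $\D_K\otimes_{k[K]}E$ in a finite-dimensional space. This intersection involves only finitely many basis elements. Let $E_0$ be the $k[K]$-span of these, and let $E_1$ be the span of the others. As $E$ embeds in $\D_K\otimes_{k[K]}E$, we have $M_0\cap E\leqslant E_0$. Therefore
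\[
M=M_1\oplus E_1,\qquad\text{where } M_1=M_0+E_0
\]
is finitely generated over $k[K]$ and $E_1$ is free.

Now put $N=A\cap K$. By Mackey's formula, $k[K]\otimes_{k[N]}I_A$ is a direct summand of $M$ over $k[K]$. Also, $I_N$ is a direct summand of $I_A$ over $k[N]$. Hence there is a $k[K]$-linear retraction $\rho\colon M\to k[K]I_N$. Choose a finitely generated $B_0\leqslant N$ with $\rho(M_1)\leqslant k[K]I_{B_0}$. Then write $E_1=E_2\oplus E_3$, with $E_2$ and $E_3$ free and $E_2$ finitely generated, so that $k[K]I_{B_0}\leqslant M_1\oplus E_2$. The map $\delta\colon N\to E_3$ that sends $g$ to the $E_3$-component of $g-1$ is a derivation. Its zero set $B$ contains $B_0$, and by Lemma~\ref{lem:DD} we have $N=B*F$ for some subgroup $F$. It follows that
\[
k[K]I_N=k[K]I_B\oplus k[K]I_F.
\]

The module $k[K]I_B$ is a direct summand of $M$ and lies in $M_1\oplus E_2$, so it is a direct summand of $M_1\oplus E_2$. Thus it is finitely generated, and so is $B$. The composite of $\rho$ with the projection to $k[K]I_F$ kills $M_1$, because $B_0\leqslant B$. So $k[K]I_F$ is a retract of $M/M_1\cong E_1$, and is projective. Its $k[F]$-summand $I_F$ is then projective over $k[F]$. Hence $\cd_k(F)\leqslant1$ and $F$ is free.
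\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
If (1) holds, then $G$ and $k[G]$ are coherent by Theorem~\ref{thm:B}. Moreover, $G$ is torsion-free and virtually free-by-$\Z^r$ for some $r$, so $\cd_k(G)<\infty$. This proves (2). That (2) implies (3) was noted in Section~\ref{sec:fin}.

Assume (3), and let $i\geqslant2$. By Lemma~\ref{lem:betti}(4), to prove (4) it suffices to consider a nontrivial finitely generated $K\leqslant G$. By Proposition~\ref{prop:split}, some finite-index subgroup of $K$ maps onto $\Z$ with kernel $B*F$, where $B$ is finitely generated and $F$ is free. The Mayer--Vietoris sequence gives $\bt{i}(B*F;k)=\bt{i}(B;k)$, which is finite because $B$ is of type $\FP(k)$. So $\bt{i}(K;k)=0$ by Lemma~\ref{lem:betti}(2) and (3).

Finally, assume (4). The module $I_G$ is of type $\FP$ and has projective dimension $n-1$. For $K\leqslant G$ and $i\geqslant 1$ we have
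\[
\Tor_i^{k[K]}(\D_K,I_G)\cong\Tor_{i+1}^{k[K]}(\D_K,k)=0.
\]
By Proposition~\ref{prop:drop}, there are a finite-index subgroup $H$ and a homomorphism $\varphi\colon H\to\Z^{n-1}$ such that $0\to I_G\to k[G]\to k\to0$ is a projective resolution over $k[\ker\varphi]$. Hence $\ker\varphi$ is free. As $\cd_k(H)=n$, the image of $\varphi$ has rank exactly $n-1$. This proves (1), together with the last assertion of the theorem.
\end{proof}

\section{Special groups and hyperbolic groups}

A finitely generated special group embeds in the right-angled Artin group $A_\Gamma$ of a finite graph $\Gamma$ \cite{HW08}, and is therefore RFRS \cite{Agol08}. The first part of the next lemma is due to Linton (see the appendix to \cite{FLS}); we give a proof for completeness.

\begin{lem}\label{lem:raag}
Let $K\leqslant A_\Gamma$.
\begin{enumerate}
\item If $K$ is finitely generated and coherent, then $K$ is of type $\FP(k)$.
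\item If $\bt{2}(-;k)$ vanishes for every subgroup of $K$, then $\bt{i}(K;k)=0$ for all $i\geqslant2$.
\end{enumerate}
\end{lem}

\begin{proof}
We induct on the number of vertices of $\Gamma$, the case of the empty graph being trivial. For a vertex $v$, the group $A_\Gamma$ is an HNN extension of $A_{\Gamma\smallsetminus v}$. So $K$ is the fundamental group of a graph of groups whose vertex and edge groups embed in $A_{\Gamma\smallsetminus v}$. For $i\geqslant3$, statement (2) now follows from the inductive hypothesis and the Mayer--Vietoris sequence with coefficients in $\D_K$.

In (1) we may take the graph to be finite. Replacing the vertex and edge groups by compatible finitely generated subgroups, we express $K$ as a direct limit of fundamental groups $K_\lambda$ of finite graphs of groups. Each $K_\lambda$ is of type $\FP(k)$, because its vertex and edge groups are, by induction. Since $K$ is finitely presented, its identity map factors through some $K_\lambda$. Then $\HH^*(K;-)$ is a natural direct summand of $\HH^*(K_\lambda;-)$, and $K$ is of type $\FP(k)$ by Brown's criterion.
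\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
All the conditions are commensurability invariants, so we may assume that $1\neq G\leqslant A_\Gamma$. Then $\cd_k(G)<\infty$, so (2) and (3) are equivalent and imply (1), by Theorem~\ref{thm:A}. If $G$ is coherent, then it satisfies condition (3) of Theorem~\ref{thm:A} by Lemma~\ref{lem:raag}(1), and so it is virtually free-by-abelian. If $G$ is of type $\FP(\Q)$, then Lemma~\ref{lem:raag}(2) shows that (4) is equivalent to condition (4) of Theorem~\ref{thm:A} with $k=\Q$.
\end{proof}

For the next two lemmas, let $G$ be a coherent hyperbolic subgroup of some $A_\Gamma$. Every finitely generated subgroup of $G$ is of type $\FP(\Q)$ by Lemma~\ref{lem:raag}. By a \emph{pair of corank $j$} we mean subgroups $A\trianglelefteq P\leqslant G$ such that $A$ is finitely generated and one-ended and $P/A\cong\Z^j$. For such a pair $\cd_\Q(A)\geqslant2$, and $\cd_\Q(P)=\cd_\Q(A)+j$ by Fel'dman's theorem on extensions with kernel of type $\FP(\Q)$ \cite[Theorem 2.4]{Feldman}. In particular, the coranks of pairs are bounded.

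\begin{lem}\label{lem:pairs}
\leavevmode
\begin{enumerate}
\item Let $N\trianglelefteq H\leqslant G$ with $H/N\cong\Z^j$. Suppose that $N=A_1*\dots*A_m*F$, where the $A_i$ are finitely generated and one-ended and $F$ is free. Then each $A_i$ is the normal subgroup in a pair of corank $j$.
\item If there is a pair $A\trianglelefteq P$ of corank $j$ with $\cd_\Q(A)\geqslant3$, then there is a pair of corank $j+1$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By the Kurosh subgroup theorem, the conjugates of the $A_i$ in $N$ are precisely the maximal finitely generated one-ended subgroups of $N$. So $H$ permutes their $m$ conjugacy classes. If $P_i$ is the normaliser of $A_i$ in $H$, then $P_iN$ has finite index in $H$, and $P_i\cap N=A_i$ because nontrivial free factors are self-normalising. Thus $P_i/A_i\cong\Z^j$.

(2) Apply Proposition~\ref{prop:split} to $A\leqslant P$, obtaining $H$ and $\chi$, and put $N=A\cap\ker\chi$. Then $N\trianglelefteq H$ and $H/N$ embeds in $(P/A)\times\Z$. Since $\chi$ is nonzero on $A\cap H$, we have $H/N\cong\Z^{j+1}$. By the theorems of Grushko and Stallings, $N$ has a decomposition as in (1). It has at least one one-ended factor, because $\cd_\Q(N)\geqslant\cd_\Q(A)-1\geqslant2$. Now apply (1).
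\end{proof}

\begin{lem}\label{lem:surface}
If $A\trianglelefteq P$ is a pair of corank $j\geqslant1$ with $\cd_\Q(A)=2$, then $A$ is a closed surface group and $j=1$.
\end{lem}

\begin{proof}
By Theorem~\ref{thm:A}, $A$ is virtually free-by-cyclic. Linton proved that a finitely generated mapping torus of a free group is hyperbolic relative to finitely many mapping tori of finitely generated free groups \cite[Theorem 1.1]{Linton}. The latter are hyperbolic when they have no Baumslag--Solitar subgroups \cite{Mutanguha}, as is the case inside $G$. Hence $A$ is hyperbolic.

An element of $P\smallsetminus A$ has infinite order modulo $A$. It cannot centralise a nontrivial element of $A$, since $G$ contains no $\Z^2$. It follows that $P/A$ embeds in $\Out(A)$, and that no nontrivial element of $P/A$ has a periodic nontrivial conjugacy class in $A$.

A one-ended hyperbolic group with infinite outer automorphism group splits over a two-ended subgroup \cite[Corollary 1.3]{BF}. If $A$ were not a closed surface group, then its canonical JSJ splitting \cite{Bowditch} would therefore be nontrivial. The edge groups of this splitting are infinite cyclic and form finitely many conjugacy classes, which $\Out(A)$ permutes. This would give a periodic conjugacy class. So $A$ is a closed surface group.

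Passing to a finite-index subgroup of $P$, we may assume that the surface is orientable and that $P$ preserves the orientation. The nontrivial elements of $P/A$ have no periodic curves, so they are pseudo-Anosov. Pseudo-Anosov mapping classes have virtually cyclic centralisers \cite{Ivanov}, and thus $j=1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:D}]
We may assume that $1\neq G\leqslant A_\Gamma$. Suppose that $G$ is coherent. A pair of maximal corank has $\cd_\Q(A)=2$ by Lemma~\ref{lem:pairs}(2), so Lemma~\ref{lem:surface} shows that all pairs have corank at most $1$. By the same two lemmas, the normal subgroup in any pair of corank $1$ is a closed surface group. By Proposition~\ref{prop:split}, a finite-index subgroup of $G$ maps onto $\Z$ with kernel $N=A_1*\dots*A_m*F$, where the $A_i$ are finitely generated and one-ended and $F$ is free. Lemma~\ref{lem:pairs}(1) now shows that each $A_i$ is a closed surface group. In particular $\cd(N)\leqslant2$ and $\cd(G)\leqslant3$.

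Conversely, suppose that a finite-index subgroup $H\leqslant G$ is $N$-by-cyclic, with $N$ as in the statement, and let $K\leqslant H$. By the Kurosh subgroup theorem, $K\cap N$ is a free product of a free group and infinite closed surface groups, so $\bt{2}(K\cap N)=0$. Then $\bt{2}(K)=0$ by Lemma~\ref{lem:betti}. Since $H$ is hyperbolic, it is of type $\FP(\Q)$, and it is coherent by Corollary~\ref{cor:C}. Hence $G$ is coherent.
\end{proof}

\begin{thebibliography}{JKS26}

\bibitem[Ago08]{Agol08} I.~Agol, \emph{Criteria for virtual fibering}, J. Topol. \textbf{1} (2008), 269--284.

\bibitem[Ago13]{Agol13} I.~Agol, \emph{The virtual Haken conjecture}, with an appendix by I.~Agol, D.~Groves, and J.~Manning, Doc. Math. \textbf{18} (2013), 1045--1087.

\bibitem[AJZ22]{AJZ} Y.~Antol\'in and A.~Jaikin-Zapirain, \emph{The Hanna Neumann conjecture for surface groups}, Compos. Math. \textbf{158} (2022), 1850--1877.

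\bibitem[BF95]{BF} M.~Bestvina and M.~Feighn, \emph{Stable actions of groups on real trees}, Invent. Math. \textbf{121} (1995), 287--321.

\bibitem[BS78]{BS} R.~Bieri and R.~Strebel, \emph{Almost finitely presented soluble groups}, Comment. Math. Helv. \textbf{53} (1978), 258--278.

\bibitem[Bow98]{Bowditch} B.~H. Bowditch, \emph{Cut points and canonical splittings of hyperbolic groups}, Acta Math. \textbf{180} (1998), 145--186.

\bibitem[Bro75]{Brown} K.~S. Brown, \emph{Homological criteria for finiteness}, Comment. Math. Helv. \textbf{50} (1975), 129--135.

\bibitem[Coh06]{Cohn} P.~M. Cohn, \emph{Free ideal rings and localization in general rings}, Cambridge University Press, 2006.

\bibitem[DD89]{DD} W.~Dicks and M.~J. Dunwoody, \emph{Groups acting on graphs}, Cambridge University Press, 1989.

\bibitem[Dun79]{Dunwoody} M.~J. Dunwoody, \emph{Accessibility and groups of cohomological dimension one}, Proc. London Math. Soc. (3) \textbf{38} (1979), 193--215.

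\bibitem[FH99]{FH} M.~Feighn and M.~Handel, \emph{Mapping tori of free group automorphisms are coherent}, Ann. of Math. (2) \textbf{149} (1999), 1061--1077.

\bibitem[Fel71]{Feldman} G.~L. Fel'dman, \emph{The homological dimension of group algebras of solvable groups}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{35} (1971), 1225--1236.

\bibitem[Fis24]{Fis24} S.~P. Fisher, \emph{On the cohomological dimension of kernels of maps to $\Z$}, arXiv:2403.18758.

\bibitem[Fis25]{Fis25} S.~P. Fisher, \emph{Novikov cohomology, finite domination, and cohomological dimension}, arXiv:2510.14796.

\bibitem[FK24]{FK} S.~P. Fisher and K.~Klinge, \emph{Dimension drop in residual chains}, arXiv:2410.08153.

\bibitem[FLS26]{FLS} S.~P. Fisher, M.~Linton, and P.~S\'anchez-Peralta, \emph{Coherent RFRS groups}, with an appendix by M.~Linton, arXiv:2603.16763.

\bibitem[FS26]{FS} S.~P. Fisher and P.~S\'anchez-Peralta, \emph{On the top-dimensional $L^2$-Betti number of residually poly-$\Z$ groups}, arXiv:2601.18594.

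\bibitem[Gr\"a20]{Grater} J.~Gr\"ater, \emph{Free division rings of fractions of crossed products of groups with Conradian left-orders}, Forum Math. \textbf{32} (2020), 739--772.

\bibitem[HW08]{HW08} F.~Haglund and D.~T. Wise, \emph{Special cube complexes}, Geom. Funct. Anal. \textbf{17} (2008), 1551--1620.

\bibitem[HW10]{HW10} F.~Haglund and D.~T. Wise, \emph{Coxeter groups are virtually special}, Adv. Math. \textbf{224} (2010), 1890--1903.

\bibitem[HL22]{HL} F.~Henneke and D.~L\'opez-\'Alvarez, \emph{Pseudo-Sylvester domains and skew Laurent polynomials over firs}, J. Algebra Appl. \textbf{21} (2022).

\bibitem[Iva92]{Ivanov} N.~V. Ivanov, \emph{Subgroups of Teichm\"uller modular groups}, American Mathematical Society, 1992.

\bibitem[JZ21]{JZ} A.~Jaikin-Zapirain, \emph{The universality of Hughes-free division rings}, Selecta Math. (N.S.) \textbf{27} (2021), Paper No.~74.

\bibitem[JKS26]{JKS} A.~Jaikin-Zapirain, M.~Kudlinska, and P.~S\'anchez-Peralta, \emph{Thurston norm, polytopes and splitting complexity}, arXiv:2606.31774.

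\bibitem[JZL25]{JZL} A.~Jaikin-Zapirain and M.~Linton, \emph{On the coherence of one-relator groups and their group algebras}, Ann. of Math. (2) \textbf{201} (2025), 909--959.

\bibitem[Kie20]{Kielak} D.~Kielak, \emph{Residually finite rationally solvable groups and virtual fibring}, J. Amer. Math. Soc. \textbf{33} (2020), 451--486.

\bibitem[KL24]{KL} D.~Kielak and M.~Linton, \emph{Virtually free-by-cyclic groups}, Geom. Funct. Anal. \textbf{34} (2024), 1580--1608.

\bibitem[Lew69]{Lewin} J.~Lewin, \emph{Free modules over free algebras and free group algebras: the Schreier technique}, Trans. Amer. Math. Soc. \textbf{145} (1969), 455--465.

\bibitem[Lin25]{Linton} M.~Linton, \emph{The geometry of subgroups of mapping tori of free groups}, arXiv:2510.03145.

\bibitem[Mut21]{Mutanguha} J.~P. Mutanguha, \emph{The dynamics and geometry of free group endomorphisms}, Adv. Math. \textbf{384} (2021), Paper No.~107714.

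\bibitem[Ran95]{Ranicki} A.~Ranicki, \emph{Finite domination and Novikov rings}, Topology \textbf{34} (1995), 619--632.

\bibitem[Wis20]{Wise} D.~T. Wise, \emph{An invitation to coherent groups}, in: What's next? The mathematical legacy of William P. Thurston, Princeton University Press, 2020, 326--414.

\end{thebibliography}

\end{document}
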